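\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}
\title{Smooth Isometric Immersions of the Hyperbolic Plane in $\RR^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hilbert proved that the hyperbolic plane has no smooth isometric immersion in $\RR^3$, and Rozendorn constructed one in $\RR^5$. We settle the remaining dimension: the hyperbolic plane has a $C^\infty$ isometric immersion in $\RR^4$. The same holds for every smooth Riemannian metric on the plane, whatever its curvature and growth. Every such metric also has a smooth isometric embedding in $\RR^5$.

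In $\RR^4$ the linearized problem is obstructed by stresses. On a flat surface these correspond to Hessians that are diagonal in a prescribed frame. As in the treatment of such Hessians by Jenssen and Kogan, the diagonal entries satisfy an over-determined first order system, the $\beta$-system. When its Frobenius condition fails, the linearized problem can be solved by differentiation alone. We construct an unbounded family of flat tori for which this happens with polynomial bounds, and we show that every metric on the plane is locally very close to members of the family.

Among the examples we obtain a smooth isometric embedding of hyperbolic $n$-space in $\RR^{4n-4}$ for each $n\geq 3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, history, and discussion}\label{intro}

\subsection{Notation and conventions}
The following notation is used throughout.
\begin{itemize}
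\item ``Smooth'' means $C^\infty$. Hyperbolic $n$-space is denoted by $\HH^n$.
\item We identify $\RR^4$ with $\CC^2$. A dot denotes the real inner product, and $\jb{x}=(1+|x|^2)^{1/2}$.
\item For a map $f$ from a planar domain to Euclidean space we write $f_i=\del_if$ and $f_{ij}=\del_i\del_jf$. The induced metric and its linearization are
\[G(f)_{ij}=f_i\cdot f_j,\qquad (L_fw)_{ij}=f_i\cdot w_j+f_j\cdot w_i.\]
Thus $G(f+w)=G(f)+L_fw+G(w)$.
\item On a compact domain $B\subset\RR^2$ with smooth boundary, $\|\cdot\|_k$ is the $C^k$ norm. The space $C_0^\infty(B)$ consists of the smooth functions that vanish to infinite order on $\del B$. They are extended by zero outside $B$. The same notation is used for vector and matrix valued functions.
\item A \emph{differential polynomial} in $f$ is a polynomial, with constant coefficients, in the components of $f$ and finitely many of their derivatives.
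\end{itemize}

\subsection{Isometric immersions of the hyperbolic plane}
A map $f$ is an isometric immersion of a Riemannian metric $g$ if $G(f)=g$. Nash \cite{nash2} showed that smooth isometric immersions exist once the dimension of the target is large enough. Finding the least such dimension for $\HH^2$ is a classical problem. We recall the main earlier results and refer to \cite{bor,gro1,gro2} for fuller accounts.
\begin{enumerate}
\item (Hilbert \cite{hil}, Efimov \cite{efi}) There is no smooth isometric immersion of $\HH^2$ in $\RR^3$. No complete surface with curvature at most $-1$ has even a $C^2$ isometric immersion in $\RR^3$.
\item (Nash \cite{nash1}, Kuiper \cite{kui}) There are $C^1$ isometric embeddings of $\HH^2$ in $\RR^3$.
\item (Blanu\v{s}a \cite{bla}, Rozendorn \cite{roz}) The plane $\HH^2$ has a smooth isometric embedding in $\RR^6$ and a smooth isometric immersion in $\RR^5$.
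\item (Henke \cite{hen}, Henke--Nettekoven \cite{hn}) The space $\HH^n$ has a smooth isometric immersion in $\RR^{4n-3}$ and a smooth isometric embedding in $\RR^{6n-6}$.
\item (Poznyak \cite{poz}, Gromov \cite{gro1}) Compact parts of a complete Riemannian plane, and Riemannian two-tori, can be isometrically immersed in $\RR^4$. Compact surfaces can be isometrically immersed in $\RR^5$.
\item (Sabitov \cite{sab}) The whole of $\HH^2$ has an isometric immersion in $\RR^4$ that is piecewise analytic but only Lipschitz globally.
\end{enumerate}
To our knowledge, the existence of a smooth isometric immersion of the whole of $\HH^2$ in $\RR^4$ has remained open since Rozendorn's work in 1960. We prove that \emph{every smooth Riemannian metric on $\RR^2$ has a smooth isometric immersion in $\RR^4$ and a smooth isometric embedding in $\RR^5$} (Theorem \ref{main}). By item (1), the least dimension for a smooth isometric immersion of $\HH^2$ is therefore four. For $n\ge3$, both dimensions in item (4) are lowered to $4n-4$ (Corollary \ref{higher}).

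\subsection{Discussion and outline}
Nash solves the linearized equation $L_fw=h$ by linear algebra, assuming that the five vectors $f_i$, $f_{ij}$ are independent. In $\RR^4$ they never are, and one differential equation is left over. The obstructions to solving it are the stresses of the surface.

Our analysis of stresses has a parallel in the work of Jenssen and Kogan \cite{jk} on entropies of conservation laws. To count the Hessians for which a prescribed frame is orthogonal, they use the lengths $\beta^i$ of the frame vectors as unknowns. These satisfy a first order algebraic-differential system to which the theorems of Frobenius and Darboux apply. For some frames the only solution is zero. We need that outcome, and we design the surface so that its frame produces it.

The approximate immersion is a tiny flat torus whose size and shape change slowly from point to point. For $\HH^2$ the shapes cannot stay in a compact set (Example \ref{ex-plane}). We therefore show that all the constants in the argument grow polynomially with the shape, while the error can be made smaller than any fixed inverse power of it.

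\begin{remark}
Several tools come from earlier work. Rapid winding around small circles goes back to Nash \cite{nash1}, and is used in items (3)--(5). Inverting an under-determined linear operator by a differential operator, and then applying Nash's implicit function theorem, is Gromov's method \cite[\S2.3]{gro1}. Our tori are Hopf tori in the sense of Pinkall \cite{pin}, who expressed their conformal type through the length and area of a spherical curve. The substitution in Proposition \ref{perturb} is adapted from Tougeron's implicit function theorem \cite{tou}.
\end{remark}

Section \ref{formulation} states the theorem, derives the $\beta$-system, and turns its incompatibility into a perturbation result. Section \ref{hopf} constructs the tori and analyzes their $\beta$-systems. Section \ref{coords} provides suitable coordinates for an arbitrary metric. The proof is completed in Section \ref{completion}, and Section \ref{examples} contains examples.

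\section{Problem formulation; stresses and the $\beta$-system}\label{formulation}

\subsection{Problem formulation}
\begin{problem}\label{prob}
Given a smooth Riemannian metric $g$ on $\RR^2$, find a smooth map $F:\RR^2\to\RR^4$ with $G(F)=g$.
\end{problem}

A \emph{double pair} of $F$ is a pair of distinct points with the same image.

\begin{theorem}\label{main}
Let $g$ be a smooth Riemannian metric on $\RR^2$, and let $r_0>0$.
\begin{itemize}
\item[(a)] There is a smooth isometric immersion $F:(\RR^2,g)\to\RR^4$ with at most countably many double pairs.
\item[(b)] There is a smooth isometric embedding $F:(\RR^2,g)\to\RR^5$.
\end{itemize}
In both cases $F$ can be chosen so that $0<|F|<r_0$ and $F(x)\to0$ as $|x|\to\infty$.
\end{theorem}

In any coordinates $(t,s)$, a metric can be written uniquely as
\begin{equation}\label{form}
g=\rho^2\big((ds+\kappa\,dt)^2+\ell^2dt^2\big),\qquad \rho>0,\quad \ell>0.
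\end{equation}
In terms of the inner products that $g$ induces on forms,
\begin{equation}\label{coeffs}
\kappa=-\frac{(dt,ds)_g}{|dt|_g^2},\qquad \ell=\frac{|dt\wedge ds|_g}{|dt|_g^2},\qquad \rho=\frac{|dt|_g}{|dt\wedge ds|_g}.
\end{equation}
We think of $\rho$ as the size and of $(\kappa,\ell)$ as the shape. Set
\[\Pi=\{(\kappa,\ell):\ \kappa>1,\ \ell>70\},\qquad W=\kappa+\ell.\]

\begin{definition}\label{slow}
A diffeomorphism $(t,s):\RR^2\to\RR^2$ is a system of \emph{$(K,A,\eps)$-slow coordinates} for $g$ if $(\kappa,\ell)$ takes values in $\Pi$ and
\[|\del^\alpha\kappa|+|\del^\alpha\ell|+|\del^\alpha\log\rho|\le\eps W^{-A}\qquad\text{for }1\le|\alpha|\le K.\]
Here the derivatives are taken with respect to $(t,s)$.
\end{definition}

We shall show that such coordinates always exist. We then solve Problem \ref{prob} in these coordinates, for suitable universal constants $K$, $A$ and $\eps$.

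\subsection{The $\beta$-system}
A \emph{stress} of a map $f$ into $\RR^4$ is a symmetric matrix function $T$ with
\begin{equation}\label{stress}
\sum_{i,j}\del_i(T^{ij}f_j)=0.
\end{equation}
Integration by parts gives $\int\sum T^{ij}(L_fw)_{ij}=0$ for compactly supported $w$. A non-zero stress thus restricts the range of $L_f$.

Suppose that $\Delta:=\det(f_1,f_2,f_{12},f_{22})\ne0$. Then there is a unique relation
\begin{equation}\label{relation}
\sum_{i,j}S^{ij}f_{ij}=\sum_j\gamma^jf_j,\qquad S^{11}=1,\quad S^{12}=S^{21}.
\end{equation}
By Cramer's rule, $\Delta S^{ij}$ and $\Delta\gamma^j$ are homogeneous differential polynomials of degree four. Hence $E:=\Delta^3\det S$ is a homogeneous differential polynomial divisible by $\Delta$. Where $E\ne0$, define $\omega_1$, $\omega_2$ and $J$ by
\begin{equation}\label{omega}
\sum_iS^{ij}\omega_i=-\gamma^j-\sum_i\del_iS^{ij},\qquad J=\del_1\omega_2-\del_2\omega_1.
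\end{equation}
The normal part of \eqref{stress} says that $T=\beta S$ for a scalar function $\beta$. The tangential part then becomes the \emph{$\beta$-system}
\begin{equation}\label{beta}
\beta(f):\qquad\qquad \del_i\beta=\omega_i\beta,\qquad i=1,2.
\end{equation}
Its Frobenius condition is $J\beta=0$. Repeated differentiation gives $(\del^\alpha J)\beta=0$ for every $\alpha$. So $\beta$ vanishes wherever $J$ or one of its derivatives does not.

\begin{observation}[Hessians with a prescribed frame]
Suppose that $G(f)$ is the identity matrix. The tangential part of \eqref{stress} is then $\sum_i\del_iT^{ij}=0$, so $T$ is locally the cofactor matrix of a Hessian $D^2\eta$. The normal part requires $D^2\eta$ to be diagonal in an orthonormal eigenframe of $S$, and it imposes one linear relation on the diagonal entries $\beta^1,\beta^2$. Thus \eqref{beta} is the system of \cite{jk} for this frame, after one unknown has been eliminated by an added algebraic constraint.
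\end{observation}

\subsection{Relation between the $\beta$-system and the linearized equation}
Transposing the derivation of the Frobenius condition gives a formula for solving $L_fw=h$.

\begin{proposition}\label{inverse}
Fix an integer $n_0\ge0$. If the integer $m\geq1$ is large enough, then
\begin{equation}\label{Q}
Q_f:=E^{2m}\sum_{n=0}^{n_0}(\del_1^nJ)^2
\end{equation}
is a homogeneous differential polynomial in $f$. Moreover, there is a linear differential operator $M_f$, whose coefficients are differential polynomials in $f$, such that
\begin{equation}\label{LM}
L_fM_fh=Q_f\,h
\end{equation}
for all smooth $f$ and all smooth symmetric matrix functions $h$.
\end{proposition}

\begin{proof}
We first allow powers of $E$ as denominators. The functions $1/\Delta$, $\gamma^j$, $\omega_i$, $J$ and the entries of $S$ and $S^{-1}$ are then admissible coefficients.

Given $h$ and a vector field $Y$, put $X=S^{-1}Y$. Since $\Delta\neq0$, the four equations
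\[f_j\cdot w=X_j\quad(j=1,2),\qquad 2f_{ij}\cdot w=\del_iX_j+\del_jX_i-h_{ij}\quad(ij=12,\,22)\]
determine $w$. For all $i,j$ we have $(L_fw)_{ij}=\del_iX_j+\del_jX_i-2f_{ij}\cdot w$. Therefore the $12$ and $22$ entries of $L_fw-h$ vanish. By \eqref{relation} and \eqref{omega}, the remaining entry equals
\begin{equation}\label{leftover}
\sum_{i,j}S^{ij}(L_fw-h)_{ij}=2\,\mathcal DY-\sum_{i,j}S^{ij}h_{ij},\qquad\text{where }\ \mathcal DY:=\sum_i(\del_i+\omega_i)Y^i.
\end{equation}
Define operators from functions to vector fields by
\[\mathcal T_0\phi=\big((\del_2+\omega_2)\phi,\,-(\del_1+\omega_1)\phi\big),\qquad
\mathcal T_{n+1}\phi=\big((\del_1^nJ)\phi,\,0\big)-\mathcal T_n\big((\del_1+\omega_1)\phi\big).\]
Then $\mathcal D\mathcal T_0\phi=J\phi$, and induction gives $\mathcal D\mathcal T_n\phi=(\del_1^nJ)\phi$.

Apply the construction of $w$ with $(\del_1^nJ)h$ in place of $h$ and with $Y=\frac12\mathcal T_n(\sum S^{ij}h_{ij})$. By \eqref{leftover}, this defines a linear differential operator $M^{(n)}$ with $L_fM^{(n)}h=(\del_1^nJ)h$. Put
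\[M_fh=\sum_{n=0}^{n_0}M^{(n)}\big(E^{2m}(\del_1^nJ)\,h\big).\]
For large $m$, neither $M_f$ nor $Q_f$ contains a denominator. The identity \eqref{LM} is polynomial in the derivatives of $f$ and $h$, and it holds when $E\ne0$. Hence it always holds. Finally, $J$ is unchanged when $f$ is multiplied by a non-zero constant, so $Q_f$ is homogeneous.
\end{proof}

We let $e$ be the degree of $Q_f$. We let $d\geq1$ be an upper bound for the order of $M_f$ and for the orders of the derivatives of $f$ that occur in $Q_f$ and $M_f$.

\subsection{A perturbation result with polynomial bounds}
We use the Nash--Moser theorem in the following form.

\begin{theorem}[{Hamilton \cite[Part III, Theorem 1.1.3]{ham}}]\label{NM}
Let $\mathcal E$ and $\mathcal F$ be tame Fr\'echet spaces, let $U\subset\mathcal E$ be open, and let $\mathcal P:U\to\mathcal F$ be a smooth tame map. If $D\mathcal P$ has a smooth tame family of right inverses $U\times\mathcal F\to\mathcal E$, then $\mathcal P$ is locally surjective. In particular, $\mathcal P(U)$ is open.
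\end{theorem}

The spaces $C^\infty(B)$ and $C_0^\infty(B)$ and their finite products are tame. Nonlinear differential operators between them are smooth tame maps. See \cite[Part II, \S\S1.3 and 2.2]{ham}.

\begin{proposition}\label{perturb}
Let $B\subset\RR^2$ be a compact domain with smooth boundary, and let $k\ge1$. There are integers $K(k)\ge k$ and $a(k)$, unchanged by translations of $B$, with the following property. Suppose that $V\ge2$, and that $f\in C^\infty(B)$ and a symmetric matrix function $h\in C_0^\infty(B)$ satisfy
\[\|f\|_{K(k)}\le V,\qquad Q_f\ge V^{-1}\ \text{ on }B,\qquad \|h\|_{K(k)}\le V^{-a(k)}.\]
Then there is $w\in C_0^\infty(B)$ with $G(f+w)=G(f)+h$ and $\|w\|_k\le V^{-k}$.
\end{proposition}

\begin{proof}
We make a substitution after which Theorem \ref{NM} applies at $f=0$, and then rescale. Write $Q=Q_f$ and $N=3d+6$. We may assume that $Q$ is not the zero polynomial.

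\emph{Step 1: the substitution.} For a symmetric matrix function $u$ and an $\RR^4$-valued function $v$, put
\begin{equation}\label{subst}
w=M_f(Q^{N-1}u)+Q^{N+1}v.
\end{equation}
We compute in the ring of differential polynomials in all the functions involved, which is an integral domain. A derivative of a multiple of $Q^n$ is a multiple of $Q^{n-1}$. Thus $w$ is divisible by $Q^{2d+5}$, and $G(w)$ is divisible by $Q^{4d+8}$. It follows that
\begin{equation}\label{Psi}
G(f+w)-G(f)=Q^Nu+L_f(Q^{N+1}v)+G(w)=Q^N\,\Psi(f,u,v)
\end{equation}
for a matrix $\Psi$ of differential polynomials. In the same way $Q_{f+w}=Q\,(1+P)$ for a differential polynomial $P(f,u,v)$. Both $\Psi$ and $P$ vanish when $u=v=0$.

\emph{Step 2: a right inverse.} Given a symmetric matrix function $\eta$, set
\[R=L_wM_f(Q^{N-1}\eta),\qquad \dot u=\eta,\qquad \dot v=-Q^{-N-1}M_{f+w}\big(R/Q_{f+w}\big).\]
The expression $R$ is divisible by $Q^{4d+8}$. Allow powers of $1+P$ as denominators. Then $R/Q_{f+w}$ is divisible by $Q^{4d+7}$, and its image under $M_{f+w}$ is divisible by $Q^{3d+7}=Q^{N+1}$. So $\dot v$ is linear in $\eta$, and its only denominators are powers of $1+P$. Differentiating \eqref{Psi} and using $L_{f+w}=L_f+L_w$ together with \eqref{LM}, we get
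\[Q^ND_{(u,v)}\Psi\,(\dot u,\dot v)=L_{f+w}M_f(Q^{N-1}\eta)+L_{f+w}(Q^{N+1}\dot v)=Q^N\eta+R-R.\]
We cancel $Q^N$ in the ring. The resulting identity $D_{(u,v)}\Psi\,(\dot u,\dot v)=\eta$ holds wherever $1+P\ne0$, even at zeros of $Q$.

\emph{Step 3: small data.} Let $U$ be the set of triples $(f,u,v)$ with $f\in C^\infty(B)$, $u,v\in C_0^\infty(B)$ and
\[\|u\|_{k+d}<1,\qquad\|v\|_k<1,\qquad\|P(f,u,v)\|_0<1.\]
It is an open neighborhood of zero. The map $\mathcal P(f,u,v)=(f,\Psi(f,u,v))$ sends $U$ into $C^\infty(B)\times C_0^\infty(B)$, and $\mathcal P(0)=0$. To solve $D\mathcal P(\dot f,\dot u,\dot v)=(\dot f,\eta)$, apply Step 2 to $\eta-D_f\Psi\,\dot f$, which lies in $C_0^\infty(B)$. This right inverse is a differential operator, so it is smooth and tame and gives $\dot u,\dot v\in C_0^\infty(B)$.

By Theorem \ref{NM} there are $K'\ge k+2d$ and $0<\delta<1$ with the following property. Whenever $f\in C^\infty(B)$ and $\eta\in C_0^\infty(B)$ have $C^{K'}$ norms at most $\delta$, the equation $\Psi(f,u,v)=\eta$ has a solution with $(f,u,v)\in U$. Each monomial in \eqref{subst} has degree at least two in $f$. Hence the corresponding $w$ satisfies
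\begin{equation}\label{small}
G(f+w)=G(f)+Q_f^N\eta,\qquad\|w\|_k\le C\|f\|_{K'}^2.
\end{equation}

\emph{Step 4: scaling.} Put $K(k)=K'+d$, and let $f,h,V$ be as in the statement. Choose $b$ with $2^{1-b}\le\delta$ and $b\geq k+2$, $C2^{k+2-b}\le1$. Set
\[\theta=V^{-b},\qquad\tilde f=\theta f,\qquad\eta=\theta^2Q_{\tilde f}^{-N}h=\theta^{2-eN}Q_f^{-N}h.\]
Then $\|\tilde f\|_{K'}\le\delta$. The norm $\|Q_f^{-N}\|_{K'}$ is bounded by a fixed power of $V$, so $\|\eta\|_{K'}\le\delta$ if $a(k)$ is large enough. Let $\tilde w$ be given by \eqref{small} for $\tilde f$ and $\eta$. Then $w=\tilde w/\theta$ satisfies $G(f+w)=G(f)+h$ and $\|w\|_k\le CV^{2-b}\le V^{-k}$.
\end{proof}

\section{Analysis of $\beta(f)$ for Hopf tori}\label{hopf}

In this section the coordinates are $(t,s)$, with $\del_1=\del_t$ and $\del_2=\del_s$. We realize each constant shape in $\Pi$ by a surface whose $\beta$-system is incompatible at every point.

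\begin{theorem}\label{models}
There are an integer $n_0$ and a smooth map $\Phi(t,s;\kappa,\ell)$ from $\RR^2\times\Pi$ to the unit sphere of $\RR^4$ with the following properties.
\begin{itemize}
\item[(i)] For fixed $(\kappa,\ell)$, the induced metric is $G(\Phi)=(ds+\kappa\,dt)^2+\ell^2dt^2$.
\item[(ii)] Each partial derivative of $\Phi$ in $(t,s,\kappa,\ell)$ is bounded on $\RR^2\times\Pi$ by a power of $W$.
\item[(iii)] With $Q$ as in \eqref{Q}, there is a constant $c$ such that $Q_\Phi\ge W^{-c}$ on $\RR^2\times\Pi$.
\end{itemize}
\end{theorem}

The proof occupies the rest of the section.

\subsection{A family of closed curves}
For $p,q>0$, define a $2\pi$-periodic curve in the unit sphere of $\CC^2$ by
\[Z(r)=\Big(\sqrt{\tfrac{1+z}2}\;e^{ip\sin r},\ \sqrt{\tfrac{1-z}2}\;e^{-ip\sin r}\Big),\qquad z=\frac{q\cos r}{\sqrt{1+q^2\cos^2r}}.\]
The component of $Z_r$ along $iZ$ is $pz\cos r$. The part of $Z_r$ orthogonal to $iZ$ has length
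\[\nu=\sqrt{\nu_1^2+\nu_2^2}>0,\qquad\nu_1=\frac{p|\cos r|}{\sqrt{1+q^2\cos^2r}},\qquad\nu_2=\frac{q|\sin r|}{2(1+q^2\cos^2r)}.\]
Integrals without limits are taken over $0\le r\le2\pi$. We have
\begin{equation}\label{ints}
\int\nu_1=\frac{4p\arctan q}{q},\qquad\int\nu_2=2\arctan q<\pi.
\end{equation}
Put $I(q)=\int z\cos r$. Writing $\asymp$ for equality up to absolute positive factors, we have $I(q)\asymp\min(q,1)$.

\begin{lemma}\label{params}
For each $(\kappa,\ell)\in\Pi$ there are unique $p,q>0$ with $pI(q)=\kappa$ and $\int\nu=\ell$. They are smooth in $(\kappa,\ell)$, and $p\asymp W$, $q\asymp\kappa/\ell$. If $\Lambda(q)$ denotes $\int\nu$ with $p=\kappa/I(q)$ and $\kappa$ fixed, then $q\Lambda'(q)\le-1$ at the solution.
\end{lemma}

\begin{proof}
Fix $\kappa$ and put $p=\kappa/I(q)$. Since $q\,\del_qz=z(1-z^2)$, the number $\mu=qI'/I$ lies between $1/(1+q^2)$ and $1$. Differentiation gives
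\[q\frac{d\nu_1}{dq}=-(\mu+z^2)\nu_1,\qquad q\frac{d\nu_2}{dq}=(1-2z^2)\nu_2\le\nu_2.\]
Using $\nu_1^2/\nu\ge\nu_1-\nu_2$ and $\mu+z^2\le2$, we obtain
\[q\frac{d\nu}{dq}\le-(\mu+z^2)\nu_1+3\nu_2.\]
If $q\le1$, then $\mu\ge\frac12$. If $q\ge1$, then $z^2\ge\frac13$ on the set where $\cos^2r\ge\frac12$. That set carries at least half of $\int\nu_1$, because $\nu_1$ increases with $|\cos r|$. In either case $\int(\mu+z^2)\nu_1\ge\frac16\int\nu_1\ge\frac16(\Lambda-\pi)$. Therefore
\[q\Lambda'\le-\tfrac16(\Lambda-\pi)+3\pi\le-1\qquad\text{whenever }\Lambda\ge70.\]
By \eqref{ints}, $\Lambda\to\infty$ as $q\to0$, and $\limsup\Lambda\le\pi$ as $q\to\infty$. So $\Lambda$ takes each value $\ell>70$ exactly once, and the implicit function theorem gives smoothness.

At the solution, $\kappa\asymp p\min(q,1)$ and $\ell\asymp\int\nu_1\asymp p/\max(q,1)$. These relations give $q\asymp\kappa/\ell$ and $p\asymp\kappa+\ell$.
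\end{proof}

\subsection{The tori and their $\beta$-systems}
Set
\[\sigma(r)=\int_0^r\nu,\qquad\psi(r)=\int_0^rpz\cos r,\qquad\zeta(\sigma(r))=e^{-i\psi(r)}Z(r).\]
The curve $\zeta$ is real analytic, has unit speed, and satisfies $\zeta'\cdot i\zeta=0$. Hence $\zeta,i\zeta,\zeta',i\zeta'$ is an orthonormal basis of $\RR^4$. Differentiating the orthogonality relations gives
\begin{equation}\label{frenet}
\zeta''=-\zeta+2H\,i\zeta'
\end{equation}
for a real analytic periodic function $H(\sigma)$.

With $p,q$ from Lemma \ref{params}, we have $\zeta(\sigma+\ell)=e^{-i\kappa}\zeta(\sigma)$. Define
\begin{equation}\label{Phi}
\Phi(t,s;\kappa,\ell)=e^{i(s+\kappa t)}\zeta(\ell t).
\end{equation}
This map has period $1$ in $t$ and period $2\pi$ in $s$, whatever the values of $\kappa$ and $\ell$. Since $\Phi_s=i\Phi$ and $\Phi_t-\kappa\Phi_s=\ell e^{i(s+\kappa t)}\zeta'$, part (i) of Theorem \ref{models} holds.

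The same formulas give $\Delta=\pm\ell^2$. By \eqref{frenet}, the relation \eqref{relation} reads
\[\Phi_{tt}-2(\kappa+\ell H)\Phi_{ts}+(\kappa^2+2\kappa\ell H-\ell^2)\Phi_{ss}=0,\qquad H=H(\ell t).\]
Thus $\gamma=0$ and $\det S=-\ell^2(1+H^2)$. In particular $|E|\ge1$. By \eqref{omega}, $\omega_1$ depends on $t$ alone and $\omega_2=-\ell^{-1}\del_t\arctan H$. Consequently
\begin{equation}\label{Jmodel}
J=-\ell^{-1}\del_t^2\arctan H,\qquad Q_\Phi\ge\sum_{n=0}^{n_0}\Theta_n^2,\qquad\text{where }\ \Theta_n:=\del_\sigma^{n+2}\arctan H.
\end{equation}

\begin{lemma}\label{nonconst}
If $\int\nu\ge70$, then the functions $\Theta_0,\Theta_1,\dots$ have no common zero.
\end{lemma}

\begin{proof}
Suppose they have one. By analyticity $\arctan H$ is an affine function of $\sigma$. Being bounded, it is constant. By \eqref{frenet}, $\zeta$ is then a sum of two exponentials whose frequencies differ by $2\sqrt{1+H^2}\ge2$. So $z=|\zeta_1|^2-|\zeta_2|^2$, where $\zeta_1,\zeta_2$ are the complex components, has a period at most $\pi$ in $\sigma$. But $z$ has only two critical points for $0\le r<2\pi$, which is a $\sigma$-interval of length at least $70$. This is a contradiction.
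\end{proof}

\subsection{Polynomial bounds}
Consider the real algebra of functions of $(r,p,q)$ generated by
\[p,\quad q,\quad\cos r,\quad\sin r,\quad(1+q^2\cos^2r)^{-1/2},\quad(1+z)^{-1/2},\quad(1-z)^{-1/2},\quad\nu^{-1}.\]
Each of the last four generators is the inverse square root of a positive polynomial in the preceding ones. So the algebra is closed under $\del_r$, $\del_p$, $\del_q$ and $\del_\sigma=\nu^{-1}\del_r$. It contains $H=\frac12\zeta''\cdot i\zeta'$, since the phase factors of the two components cancel in this product.

Adjoin $(1+H^2)^{-1}$ and call the result $\mathcal A$. This algebra is finitely generated, is closed under the same derivatives, and contains every $\Theta_n$. Its elements are continuous semialgebraic functions of
\[(p,p^{-1},q,q^{-1},\cos r,\sin r),\]
a point that ranges over a closed semialgebraic subset $\Sigma$ of $\RR^6$. A continuous semialgebraic function on a closed semialgebraic set has at most polynomial growth \cite[Proposition 2.6.2]{bcr}. By Lemma \ref{params}, every element of $\mathcal A$ is therefore bounded by a power of $W$ at the parameter values in use. Constant factors can be absorbed because $W>71$.

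\begin{proof}[Proof of Theorem \ref{models}(ii)]
For $0\le r\le2\pi$, all derivatives of $Z$, $\sigma$, $\psi$ and $I$ in $(r,p,q)$ are bounded by powers of $W$. The function $q(\kappa,\ell)$ is defined by $\Lambda=\ell$, and $p=\kappa/I(q)$. Implicit differentiation introduces only the denominators $I(q)$ and $\Lambda'(q)$, whose reciprocals are bounded by powers of $W$ by Lemma \ref{params}.

For $0\le t\le1$, the function $r(t,\kappa,\ell)\in[0,2\pi]$ is defined by $\sigma(r)=\ell t$. Here the only new denominator is $\nu$, and $\nu^{-1}\in\mathcal A$. The chain rule now proves (ii) for $0\le t\le1$. The period in $t$ does not depend on $(\kappa,\ell)$, so the bounds hold for all $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{models}(iii)]
The ring $\mathcal A$ is Noetherian. Choose $n_0$ so that $\Theta_0,\dots,\Theta_{n_0}$ generate the ideal generated by all the $\Theta_n$.

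The condition $\int\nu\ge70$ need not be semialgebraic, so we replace it by a weaker one that is. By \eqref{ints},
\[\frac{\pi p}{\max(q,1)}\le\int\nu\le\frac{2\pi p}{\max(q,1)}+\pi.\]
Hence the parameter values in use lie in the closed semialgebraic set $\Sigma'\subset\Sigma$ defined by $p\ge10\max(q,1)$. On $\Sigma'$ we have $\int\nu\ge10\pi$. The proof of Lemma \ref{nonconst} still applies there, since a function with a period at most $\pi$ has more than two critical points on an interval of length $10\pi$.

Thus $\sum_{n\le n_0}\Theta_n^2>0$ on $\Sigma'$. Its reciprocal is continuous and semialgebraic on $\Sigma'$, and so it is bounded by a power of $W$. Now (iii) follows from \eqref{Jmodel}.
\end{proof}

From here on, $n_0$ has this value, and $Q$, $M$, $d$ and $e$ are fixed accordingly.

\section{Existence of slow coordinates}\label{coords}

\subsection{Reduction to polynomial growth}
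\begin{lemma}\label{tempered}
Every smooth metric on $\RR^2$ has global coordinates $x\in\RR^2$ in which
\[|\del^\alpha g_{ij}|\le C_\alpha\jb x\quad\text{for all }\alpha,\qquad g\ge C^{-1}\jb x^{-5}|dx|^2.\]
\end{lemma}

\begin{proof}
Let $X$ be the original coordinates. Choose $r_1\ge1$ and $r_{n+1}\ge r_n+1$ so that, on the disc $|X|\le n+2$, the number $r_n$ bounds both the $C^n$ norm of the matrix of $g$ and the norm of its inverse. Let $\chi$ be smooth and non-decreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
\[R(r)=\arctan r+\sum_{n\ge1}\chi(r-r_n),\qquad X=R(|x|)\frac{x}{|x|}.\]
The map $x\mapsto X$ is a diffeomorphism of $\RR^2$. Its derivatives of each positive order are bounded. The singular values of its differential are $R'(|x|)$ and $R(|x|)/|x|$, and both are at least $\jb x^{-2}$.

If $r_n\le|x|\le r_{n+1}$, then $|X|\le n+2$. So at $X$ the original matrix, its derivatives up to order $n$, and its inverse are all bounded by $|x|$. Both estimates follow from the chain rule.
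\end{proof}

\subsection{Stretching the coordinates}
\begin{proposition}\label{slow-exist}
Let $g$ be a smooth metric on $\RR^2$, and let $K,A\ge1$ and $\eps>0$. There are $(K,A,\eps)$-slow coordinates for $g$ in which $\rho\le\eps$ and $\rho\to0$ at infinity.
\end{proposition}

\begin{proof}
Use the coordinates of Lemma \ref{tempered}. For every covector $\xi$,
\begin{equation}\label{compare}
C^{-1}\jb x^{-1/2}|\xi|\le|\xi|_g\le C\jb x^{5/2}|\xi|,\qquad|dx_1\wedge dx_2|_g\ge C^{-1}\jb x^{-1}.
\end{equation}
The construction has two parameters, an integer $m\ge9$ and a number $\lambda\ge1$. Multiplicative constants may depend on $m$, but not on $\lambda$.

\emph{Step 1: the coordinates.} Put $y_1=C_1\jb x^{m+3}x_1$ and $y_2=\jb x^mx_2$. Then $|dy_1|\ge C_1\jb x^{m+3}$ and $|dy_2|\le(m+1)\jb x^m$. By \eqref{compare} we can fix $C_1\ge1$ so that
\begin{equation}\label{dominate}
|dy_1|_g\ge10\,|dy_2|_g.
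\end{equation}
We also have $\jb y\ge C^{-1}\jb x^m$ and
\begin{equation}\label{jac}
dy_1\wedge dy_2=C_1\jb x^{2m+3}\Big(1+\frac{(m+3)x_1^2+mx_2^2}{\jb x^2}\Big)dx_1\wedge dx_2.
\end{equation}
Let $\delta=9/m\le1$. With a constant $C_2\ge1$ to be fixed in Step 2, define
\[t=\lambda(y_1+y_2),\qquad s=-\lambda C_2\jb y^\delta y_1.\]
Then $ds=-\lambda C_2\jb y^\delta\xi$, where
\[\xi=(1+b_1)\,dy_1+b_2\,dy_2,\qquad b_i=\frac{\delta y_1y_i}{\jb y^2},\qquad b_1\ge0,\quad|b_2|\le\tfrac12.\]
We have $\xi\wedge(dy_1+dy_2)=(1+b_1-b_2)\,dy_1\wedge dy_2$ with $1+b_1-b_2\ge\frac12$. So $x\mapsto(t,s)$ is a local diffeomorphism. It is proper, because bounds on $t$ and $s$ give bounds on $y$ and hence on $x$. It is therefore a diffeomorphism of $\RR^2$.

\emph{Step 2: the shape lies in $\Pi$.} By \eqref{dominate}, $(\xi,dy_1+dy_2)_g\ge0.8\,|dy_1|_g^2$ and $|dy_1+dy_2|_g\le1.1\,|dy_1|_g$. So \eqref{coeffs} gives $\kappa\ge C_2/2$. From \eqref{coeffs}, \eqref{compare} and \eqref{jac} we get
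\[\ell\ge C^{-1}C_2\jb y^\delta\,\frac{\jb x^{2m+2}}{\jb x^{2m+11}}\ge\frac{C_2}{C'},\]
where $C$ and $C'$ do not depend on $C_2$. Fix $C_2$ so that $\kappa>1$ and $\ell>70$ everywhere.

\emph{Step 3: the derivatives.} Call a function of $x$, depending on $m$, \emph{moderate} if each of its $x$-derivatives is $O(\jb x^c)$. The exponent $c$ may depend on the order of the derivative, but not on $m$. Sums, products and derivatives of moderate functions are moderate. Suppose a moderate function is bounded below by $C^{-1}\jb x^{-c}$, with $c$ independent of $m$. Then its powers with exponents in $[-1,1]$ are moderate too.

The entries of $g$ and $g^{-1}$ are moderate. So are the functions
\[\jb x^{-m},\qquad\jb x^{-m}y_i,\qquad\jb x^{-m}\del_{x_j}y_i,\qquad\jb x^{-m}\jb y,\qquad b_i,\qquad\jb y^\delta=\jb x^9\big(\jb x^{-m}\jb y\big)^\delta.\]
Hence $dt=\lambda\jb x^m\tau^1$ and $ds=\lambda\jb x^m\tau^2$, where the forms $\tau^1,\tau^2$ have moderate coefficients independent of $\lambda$. By \eqref{jac}, $|\tau^1\wedge\tau^2|\ge\frac12$.

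It follows from \eqref{coeffs} that $\kappa$, $\ell$, $\lambda\jb x^m\rho$ and the first $x$-derivatives of $\log\rho$ are moderate and independent of $\lambda$. Each of $\del_t$ and $\del_s$ is $\lambda^{-1}\jb x^{-m}$ times a vector field with moderate coefficients. The class of functions of the form $\jb x^{-m}\cdot(\text{moderate})$ is closed under $x$-derivatives. So there is an exponent $c$, independent of $m$, such that
\[W\le C\jb x^c,\qquad\rho+|\del^\alpha\kappa|+|\del^\alpha\ell|+|\del^\alpha\log\rho|\le C\lambda^{-1}\jb x^{c-m}\quad(1\le|\alpha|\le K),\]
where $\del^\alpha$ refers to $(t,s)$. Choose first $m>c(A+1)$, and then $\lambda$ large.
\end{proof}

\section{Completion of the proof of Theorem \ref{main}}\label{completion}

\subsection{Setup}
For $j\in\ZZ^2$, let $B_j$ be the closed unit disc centered at $j$ in the $(t,s)$-plane. Fix a partition of unity $\chi_j=\chi_0(\cdot-j)$, with $\chi_j$ supported in the interior of $B_j$. Number the residue classes of $\ZZ^2$ modulo $3$ from $1$ to $9$. Discs in the same class are disjoint. Each disc meets $13$ discs, counting itself.

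We choose the constants in the following order.
\begin{itemize}
\item Using Proposition \ref{perturb} for the unit disc, put $k_9=\max(d,e+1)$ and $k_{i-1}=K(k_i)$ for $i=9,\dots,1$. Set
\[K=k_0+1,\qquad a=2+\max\{e+1,\,a(k_1),\dots,a(k_9)\},\qquad C_0=1+13\cdot2^{e+2}.\]
\item By Theorem \ref{models}, fix $c>0$ such that $\|\Phi(\cdot\,;\kappa,\ell)\|_K\le W^c$ and $Q_\Phi\ge W^{-c}$ for all $(\kappa,\ell)\in\Pi$.
\item Fix a large number $V_*\ge2$ depending only on these choices. The requirements on it appear below.
\item Finally, take $A$ large and then $\eps$ small, with $\eps<r_0/3$.
\end{itemize}

Write $g$ in the coordinates of Proposition \ref{slow-exist}. Let $\rho_j,\kappa_j,\ell_j,W_j$ be the values of $\rho,\kappa,\ell,W$ at the point $j$, and put
\[\Phi_j=\Phi(\cdot\,;\kappa_j,\ell_j),\qquad V_j=V_*W_j^c.\]
Our approximate solution and its error are
\[f^{(0)}(t,s)=\rho(t,s)\,\Phi\big(t,s;\kappa(t,s),\ell(t,s)\big),\qquad h=g-G(f^{(0)}).\]

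By Definition \ref{slow}, the gradients of $\log\rho$ and $\log W$ are $O(\eps)$. For small $\eps$ we therefore have $W^{-A}\le2W_j^{-A}$ on $B_j$, and
\begin{equation}\label{neighbors}
\tfrac12\le\rho_{j'}/\rho_j\le2,\qquad\tfrac12\le V_{j'}/V_j\le2\qquad\text{whenever }B_j\cap B_{j'}\ne\emptyset.
\end{equation}
On $B_j$, the functions $\log(\rho/\rho_j)$, $\kappa-\kappa_j$ and $\ell-\ell_j$ have $C^K$ norms at most $C\eps W_j^{-A}$. Since $\Pi$ is convex, the mean value theorem and Theorem \ref{models}(i),(ii) give
\begin{equation}\label{approx}
\|\rho_j^{-1}f^{(0)}-\Phi_j\|_K+\|\rho_j^{-2}g-G(\Phi_j)\|_K\le C\eps W_j^{c'-A}\le V_j^{-a}\qquad\text{on }B_j.
\end{equation}
Here $C$ and $c'$ depend only on $K$. The last inequality holds once $A\ge c'+ac$ and $\eps$ is small. If $V_*$ is large, it follows that
\begin{equation}\label{error}
\|\rho_j^{-2}\chi_jh\|_{k_0}\le CV_j^{1-a}\le V_j^{2-a}.
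\end{equation}

We make one more requirement on $V_*$. For $d\le k\le K$ and any smooth $\phi:B_j\to\RR^4$, we need
\begin{equation}\label{stable}
\|\phi-\Phi_j\|_k\le C_0V_j^{-e-1}\qquad\Longrightarrow\qquad\|\phi\|_k\le V_j\ \text{ and }\ Q_\phi\ge V_j^{-1}.
\end{equation}
For large $V_*$, the first conclusion follows from $\|\Phi_j\|_K\le V_j/V_*$. The second follows from $Q_{\Phi_j}\ge V_*/V_j$ and
\[|Q_\phi-Q_{\Phi_j}|\le CV_j^{e-1}\|\phi-\Phi_j\|_d\le CC_0V_j^{-2}.\]

\subsection{Removing the error in nine steps}
For $i=1,\dots,9$ we construct maps
\[f^{(i)}=f^{(i-1)}+\sum_{j\text{ in class }i}\rho_jw^j,\qquad w^j\in C_0^\infty(B_j),\quad\|w^j\|_{k_i}\le V_j^{-k_i},\]
such that
\begin{equation}\label{induct}
G(f^{(i)})=G(f^{(i-1)})+\sum_{j\text{ in class }i}\chi_jh.
\end{equation}

Suppose that $f^{(0)},\dots,f^{(i)}$ have been constructed, where $0\le i\le9$. Recall that $k_0\ge\dots\ge k_9\ge e+1$, and that at most $13$ corrections affect a given disc. So \eqref{neighbors} and \eqref{approx} give
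\begin{equation}\label{close}
\|\rho_j^{-1}f^{(i)}-\Phi_j\|_{k_i}\le C_0V_j^{-e-1}\qquad\text{on every }B_j.
\end{equation}
If $i<9$, take $j$ in class $i+1$. By \eqref{error}, \eqref{stable} and \eqref{close}, Proposition \ref{perturb} applies on $B_j$ with $k=k_{i+1}$ and $V=V_j$, to the map $\rho_j^{-1}f^{(i)}$ and the error $\rho_j^{-2}\chi_jh$. Let $w^j$ be the resulting correction. The discs in this class are disjoint, so \eqref{induct} holds at step $i+1$.

All the sums are locally finite, so $f:=f^{(9)}$ is smooth. Adding the nine identities \eqref{induct} gives
\[G(f)=G(f^{(0)})+h=g.\]
This solves Problem \ref{prob}. By \eqref{stable} and \eqref{close}, $Q_f>0$ everywhere. Since $|\Phi_j|=1$ and $V_*$ is large, \eqref{close} also gives $\rho_j/2\le|f|\le2\rho_j$ on $B_j$. Hence
\begin{equation}\label{size}
0<|f|\le2\eps,\qquad f\to0\ \text{ at infinity}.
\end{equation}

\subsection{General position}
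Let $n$ be $4$ or $5$, and regard $\RR^4$ as a subspace of $\RR^n$. We perturb $f$ to an isometric immersion $F$ into $\RR^n$ for which $0$ is a regular value of
\[\delta F(x,x')=F(x)-F(x'),\qquad x\ne x'.\]

Choose a locally finite family of closed discs $D_i'$, with smaller concentric closed discs $D_i$ that cover the plane. Since $f$ is an immersion, we can take each $D_i'$ so small that $f$ is injective on the concentric disc of three times its radius. Then $f$ is injective on $D_i'\cup D_j'$ whenever these two discs meet. Call such a pair $(i,j)$ \emph{near}.

Call $(i,j)$ \emph{critical} if it is not near and $\frac13\le|f(x)|/|f(x')|\le3$ for some $x\in D_i$ and $x'\in D_j$. By \eqref{size} and local finiteness, each index occurs in only finitely many near or critical pairs.

Starting from $F=f$, we treat the critical pairs one at a time. We preserve the equation $G(F)=g$ and the following conditions.
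\begin{itemize}
\item The first four components of $F$ form a map with $Q>0$, and $|F-f|<|f|/2$.
\item The map $F$ is injective on $D_i\cup D_j$ for every near pair.
\item For every critical pair already treated, $\delta F$ is a submersion at each of its zeros in $D_i\times D_j$.
\end{itemize}
Perturbations supported in a fixed disc affect these conditions only on finitely many compact sets. So the conditions survive every such perturbation that is small enough in $C^d$.

To treat a critical pair $(i,j)$, take a smooth function $\chi$ that is supported in the interior of $D_i'$ and equals $1$ near $D_i$. By Sard's theorem there are arbitrarily small $v\in\RR^n$ such that $-v$ is a regular value of $\delta F$. The error $g-G(F+\chi v)$ is supported in the interior of the annulus $B=D_i'\setminus\operatorname{int}D_i$, and it tends to zero in $C^\infty$ with $v$.

Apply Proposition \ref{perturb} on $B$ to the first four components of $F+\chi v$, taking $k=d$, then $V$ large, and then $v$ small. This removes the error by a correction that is supported in $B$ and arbitrarily small in $C^d$. The new map equals $F+v$ on $D_i$ and $F$ on $D_j$, so the pair $(i,j)$ has been treated.

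Each compact set is modified only finitely often. The process therefore gives a smooth isometric immersion $F$ that satisfies all three conditions. If a pair is neither near nor critical, then $F(D_i)\cap F(D_j)=\emptyset$, because $|f|/2<|F|<3|f|/2$. Thus $0$ is a regular value of $\delta F$. By \eqref{size}, $0<|F|<3\eps<r_0$ and $F\to0$ at infinity.

If $n=4$, the double pairs form a manifold of dimension zero, so there are at most countably many. If $n=5$ there are none. In that case $F$ is an injective immersion that is proper as a map into $\RR^5\setminus\{0\}$, and so it is an embedding. This proves Theorem \ref{main}. \qed

\section{Examples}\label{examples}

\subsection{Surfaces}
\begin{example}\label{ex-product}
{\sc A flat torus with a stress.} The product torus $f=(c_1e^{it},c_2e^{is})$ has $f_{ts}=0$. So the constant matrix with $T^{12}=1$ and $T^{11}=T^{22}=0$ is a stress. The equation $L_fw=h$ has no compactly supported solution unless $\int h_{12}=0$. Hence $Q_f=0$ by \eqref{LM}, and product tori cannot replace those of Section \ref{hopf}.
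\end{example}

\begin{example}\label{ex-plane}
{\sc The hyperbolic plane.} Theorem \ref{main} applies to $g=dy^2+e^{2y}dx^2$. Thus $\HH^2$ has a smooth isometric immersion in every ball of $\RR^4$ and a smooth isometric embedding in every ball of $\RR^5$. The same is true of every complete simply connected surface with curvature at most $-1$. By Efimov's theorem, four is the least dimension for a smooth isometric immersion of each of these surfaces.

The function $W$ is unbounded in any slow coordinates for $\HH^2$. Otherwise the coordinates would define a quasiconformal diffeomorphism from the unit disc onto the plane, and there is no such map. This is why we needed polynomial bounds on an unbounded family of tori.
\end{example}

\subsection{Hyperbolic spaces of higher dimension}
\begin{corollary}\label{higher}
For $n\ge3$, the space $\HH^n$ has a smooth isometric embedding in $\RR^{4n-4}$.
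\end{corollary}

\begin{proof}
The metric $(n-1)^{-1}dy^2+e^{2y}dx^2$ is that of a rescaled hyperbolic plane. Let $F(y,x)$ be an immersion of it given by Theorem \ref{main}(a). Two distinct points lie on exactly two common horocycles, and $F$ has at most countably many double pairs. After composing $F$ with an isometry, we may therefore assume that no double pair lies on a horocycle $y=\text{const}$.

Let $\mathcal Y$ be the countable set of $y$-coordinates of points that occur in double pairs, and choose $c\notin\mathcal Y-\mathcal Y$. The map
\[(y,x_1,\dots,x_{n-1})\longmapsto\big(F(y+c,e^{-c}x_1),\,F(y,x_2),\,\dots,\,F(y,x_{n-1})\big)\]
induces the metric $dy^2+e^{2y}\sum dx_j^2$ of $\HH^n$.

Suppose that two points have the same image. If their coordinates $y$ and $y'$ differ, the first two components show that $y+c$ and $y$ both lie in $\mathcal Y$, which is impossible. So $y=y'$. No double pair lies on one of our horocycles, so $x_j=x_j'$ for every $j$. The map is thus injective. It is also proper as a map into $(\RR^4\setminus\{0\})^{n-1}$, and hence it is an embedding.
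\end{proof}

\begin{remark}
Our maps have bounded image. We do not decide whether $\HH^2$ has a smooth isometric immersion in $\RR^4$ that is injective or proper. Nor do we address whether $\HH^n$ can be isometrically immersed in $\RR^{2n-1}$ for $n\ge3$.
\end{remark}

\end{document}
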